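\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\JS}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\un}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\title[Temperley--Lieb categories and inclusions of C*-algebras]
{Temperley--Lieb categories and inclusions of C*-algebras:\\
action on the Jiang--Su algebra,\\ values of the index}
\author{Claude}
\date{Autonomous unpublished manuscript}
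\begin{document}
\maketitle

\textsc{R\'esum\'e :} On d\'etermine les indices des sous-alg\`ebres irr\'eductibles de l'alg\`ebre de Jiang--Su et des alg\`ebres UHF : ce sont $1$, $2$, $3$ et tous les r\'eels sup\'erieurs ou \'egaux \`a $4$.

\medskip
\textsc{Abstract :} We solve Jones's index problem for the Jiang--Su algebra $\JS$ and for the UHF algebras. The indices of their irreducible subalgebras are exactly $1$, $2$, $3$ and the real numbers $\lambda\geq 4$.

For every $\lambda\geq4$ we construct an inclusion of $\JS$ in itself with index $\lambda$ whose higher relative commutants are the Temperley--Lieb algebras. Every simple unital $\JS$-stable C*-algebra therefore has such a subalgebra, and carries an outer action of the representation category of $SO_q(3)$ for each $q\in(0,1]$.

\medskip
\textsc{AMS subject classification :} 46L37, 46L35, 46L80, 18M20.

\medskip
\textsc{Keywords :} Index, Temperley--Lieb algebras, commuting squares, Jiang--Su algebra, action.

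\tableofcontents

\section{Introduction}

Consider an irreducible inclusion $N\subset M$ of finite index $\lambda$, with Jones tower
$$N\subset M\stackrel{e_1}{\subset}M_1\stackrel{e_2}{\subset}M_2\subset\cdots$$
Its relative commutants always contain the Temperley--Lieb algebras generated by the $e_i$. When $\lambda<4$, M.-C. David [Da], following D. Nikshych and L. Vainerman [NV], describes this symmetry by a self-dual finite C*-quantum groupoid. She also uses a ladder of commuting squares to make connected finite quantum groupoids act outerly on the hyperfinite factor $R$.

When $\lambda\geq4$, the Temperley--Lieb symmetry has infinite depth and no finite quantum groupoid describes it. S. Popa realizes it for every $\lambda$ on non-hyperfinite factors [Po1]. Which values occur for irreducible subfactors of $R$ is the first problem of V. Jones [J]. We refer to [BC], [K2] and [Po2] for known values, and to [Po2] for the conjecture that a whole interval above $4$ is missing.

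Y. Watatani's index [W] allows one to ask the same question for simple nuclear C*-algebras. In the purely infinite case, first studied by M. Izumi [I1], every $\lambda\geq4$ is available: K. Kitamura makes every countable unitary tensor category act outerly on $\cO_2$ [K1]; see also [GKN]. The finite counterparts of $R$ are the UHF algebras and the Jiang--Su algebra $\JS$ [JS]. The second is the essential case, since every classifiable simple C*-algebra absorbs it tensorially. It is also a restrictive case: $\JS$ has no projection other than $0$ and $1$, and anomalous actions of finite groups on it do not exist [EG]. The closest result to ours is a recent theorem of Kitamura [K2]. It gives outer actions on $\JS$ of the representation categories of several compact quantum groups of Kac type, among them $S_n^+$. This provides Temperley--Lieb symmetries when $\lambda$ is an integer.

We prove that all real values $\lambda\geq4$ occur, and we determine the set of indices completely.

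\begin{thm}
\begin{enumerate}
\item Let $\lambda\geq4$ be a real number and $d\geq4$ an integer. There is an irreducible inclusion $N\subset M$ of index $\lambda$, with $N\simeq M\simeq\JS$, such that $M$ is a free right $N$-module of rank $d$ and $N'\cap M_j$ is generated by $1,e_1,\dots,e_j$ for every $j$.
\item The set of indices of the irreducible subalgebras of finite index in $\JS$, or in any infinite-dimensional UHF algebra, is
$$\{1,2,3\}\cup[4,\infty).$$
\end{enumerate}
\end{thm}

As far as we know, no non-integer value was known for these algebras. The integrality imposed by $K$-theory bears on $d$, and the theorem shows that above $4$ it imposes nothing on $\lambda$. The theorem does not settle the problem for $R$: when $\lambda\neq d$, our inclusions become reducible in the weak closure (\ref{weak}).

Part 2 contains the definitions and the results that we quote.

In part 3 we build two model inclusions of index $\lambda$, between UHF algebras of types $d^\infty$ and $(d+1)^\infty$. We start from the algebra of S. Doplicher and J. Roberts [DR] and make it finite by balancing its grading against that of a Cuntz algebra. Y. Suzuki uses trace-scaling in a similar way for group actions [Su].

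In part 4 we show that each orthonormal basis of an inclusion determines a commuting square from each model into that inclusion, tensored with a UHF algebra. This square depends naturally and continuously on the basis. It replaces the finite-dimensional representations used in [K2].

In part 5 we join the two models along an interval and pass to an inductive limit. The scheme is the one by which M. R{\o}rdam and W. Winter describe $\JS$ [RW]. Part 4 is what allows the connecting map to be a commuting square.

In part 6 we obtain the restriction below $4$.

\section{Inclusions of finite index}

All C*-algebras and inclusions are unital, and tensor products are spatial. We write $U_n$ for the UHF algebra of type $n^\infty$, and $\tr$ for the tracial state of a UHF algebra.

\subsection{Index, bases and tower [W]}
Let $E:M\to N$ be a conditional expectation. A \textbf{quasi-basis} is a finite family $(b_i)$ in $M$ such that $a=\sum_i b_iE(b_i^*a)$ for all $a\in M$. If one exists, $E$ is faithful, and the \textbf{index} $\sum_ib_ib_i^*$ is central in $M$ and independent of the quasi-basis. The inclusion is \textbf{irreducible} if $N'\cap M=\C$. In that case $E$ is unique.

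\begin{defn}
A \textbf{$\lambda$-inclusion} is an inclusion with a conditional expectation of index $\lambda1$. It is a \textbf{$(\lambda,d)$-inclusion} if it has a quasi-basis $b=(b_1,\dots,b_d)$ with $E(b_i^*b_j)=\delta_{ij}1$. Such a family is called a \textbf{basis}.
\end{defn}

If $b$ is a basis, the bases with $d$ elements are the rows $bu$, with $u$ unitary in $\Mat_d(N)$.

The basic construction $M_1$ of a $\lambda$-inclusion is spanned by $Me_1M$. The formula $E_1(ae_1a')=\lambda^{-1}aa'$ makes $M\subset M_1$ a $\lambda$-inclusion. Iterating gives the tower $(M_j)$, with $M_0=M$. We put
$$\TL_j=C^*(1,e_1,\dots,e_j)\subset N'\cap M_j .$$
The composite expectation $\E:M_j\to N$ is faithful. On $\TL_j$ it is the Markov trace.

\subsection{Morphisms}\label{morph}
A \textbf{morphism} between two $\lambda$-inclusions $N\subset M$ and $\tilde N\subset\tilde M$ is a unital $*$-homomorphism $f:M\to\tilde M$ such that $fE=\tilde Ef$. An injective morphism is a commuting square.

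\begin{lem}
A morphism sends quasi-bases to quasi-bases. It extends to the towers, preserving the Jones projections and the expectations. If it is injective on $N$, these extensions are injective.
\end{lem}

\begin{proof}
The element $p=\sum_if(b_i)e_1f(b_i)^*$ is a projection, and $E_1(p)=\lambda^{-1}f(\sum_i b_ib_i^*)=1$. Hence $p=1$, which means that $(f(b_i))$ is a quasi-basis. The quasi-basis identifies $M_1$ with the corner of a matrix algebra over $N$ cut by the projection $(E(b_i^*b_j))_{ij}$, and we extend $f$ entrywise. Injectivity follows from the faithfulness of $\E$.
\end{proof}

Tensoring a $(\lambda,d)$-inclusion with a C*-algebra gives a $(\lambda,d)$-inclusion. So does an inductive limit along injective morphisms. Both operations commute with the formation of the tower.

\subsection{The Temperley--Lieb category}\label{TL}
Let $\lambda=\delta^2$ with $\delta\geq2$. The Temperley--Lieb category $\cT$ is the strict C*-tensor category, with direct sums and subobjects, generated by an object $x$ and an isometry $r:\un\to x\otimes x$ subject to
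$$(r^*\otimes1_x)(1_x\otimes r)=\delta^{-1}1_x$$
(see [GHJ] and [NT, 2.5]). We write $vw$ for $v\otimes w$. The simple objects $x_0=\un$, $x_1=x$, $x_2,\dots$ satisfy $xx_j\simeq x_{j-1}\oplus x_{j+1}$ for $j\geq1$. The Grothendieck ring is $\Z[x]$. The class of $x_j$ is a monic polynomial of degree $j$, with the parity of $j$, which is positive on $[2,\infty)$. The algebra $\End(x^{j+1})$ is generated by $1$ and the $j$ projections $1\otimes rr^*\otimes1$.

The partial trace of $T:vx\to v'x$ is
$$\tr_x(T)=(1_{v'}\otimes r^*)(T\otimes1_x)(1_v\otimes r).$$
Write $e$ for $1\otimes rr^*$, acting on the last two factors. The following standard formulas hold whenever they make sense:
\begin{equation}\label{pt}
\begin{gathered}
e(T\otimes1_x)e=(\tr_x(T)\otimes1_{xx})e,\qquad \tr_x(e)=\lambda^{-1}1,\\
Te=\lambda(\tr_x(Te)\otimes1_x)e,\qquad T\leq\lambda\,\tr_x(T)\otimes1_x\quad(T\geq0).
\end{gathered}
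\end{equation}

\subsection{Action on the bimodules of an inclusion}\label{F}
Let $N\subset M$ be a $\lambda$-inclusion. Consider the correspondences ${}_NM_M$ and ${}_MM_N$, with inner products $a^*a'$ and $E(a^*a')$. The maps
$$N\to M,\quad a\mapsto a,\qquad\qquad M\to M\otimes_NM,\quad a\mapsto\delta^{-1}\sum_iab_i\otimes b_i^*$$
are isometries of bimodules. Their adjoints are $E$ and $\delta^{-1}$ times the multiplication, and they satisfy the relation imposed on $r$. Shading the diagrams therefore gives a $*$-functor $F$ on $\cT$, with values in bimodule maps, such that
$$F(x^{2k})={}_N(M^{\otimes_Nk})_N,\qquad F(x^{2k+1})={}_N(M^{\otimes_Nk}\otimes_NM)_M ,$$
$$F(1_{xx}\otimes T)=1\otimes F(T),\qquad F(T\otimes1_x)=F(T)\otimes1 .$$
The even part of $\cT$ is the representation category of $SO_q(3)$, where $\delta=q+q^{-1}$. The restriction of $F$ to it is an action on $N$. This action is called \textbf{outer} if it is fully faithful. That is the case when $N'\cap M_j=\TL_j$ for all $j$, by Frobenius reciprocity and because $N'\cap M_{2k-1}$ is the algebra of bimodule endomorphisms of $F(x^{2k})$.

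\subsection{The Jiang--Su algebra}\label{class}
The algebra $\JS$ is simple, separable and nuclear, has a unique tracial state, and the inclusion $\C\subset\JS$ is a $KK$-equivalence. It satisfies $\JS\otimes\JS\simeq\JS$, and infinite-dimensional UHF algebras are $\JS$-stable [JS]. We quote three results.

\begin{thm}[{[TWW], [CETWW]}]
Two unital, simple, separable, nuclear, $\JS$-stable C*-algebras which satisfy the universal coefficient theorem (UCT) and have a unique tracial state are isomorphic as soon as there is an isomorphism of their invariants $(K_0,[1],K_1)$ compatible with the traces on $K_0$.
\end{thm}

In our applications $K_0$ is a subgroup of $\mathbb Q$ and $[1]=1$, so the compatibility is automatic.

\begin{prop}[{[RW, 3.3]}]
If $n,n'\geq2$ are coprime, the algebra of continuous paths in $U_{n'}\otimes U_n$ which start in $1\otimes U_n$ and end in $U_{n'}\otimes1$ embeds unitally in $\JS$.
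\end{prop}

\begin{prop}[{[TW, 3.4]}]
The inductive limit of a sequence of separable $\JS$-stable C*-algebras is $\JS$-stable.
\end{prop}

\section{Inclusions of UHF algebras associated with the Temperley--Lieb category}

\subsection{Notation}
Until the end of part 5 we fix a real number $\lambda=\delta^2\geq4$ and an integer $d\geq4$. The integer $n$ is $d$ or $d+1$, and we put
$$z=xx\quad\text{if }n=d,\qquad\qquad z=xx\oplus\un\quad\text{if }n=d+1.$$
Let $\iota:xx\to z$ be the canonical isometry. The character $\chi$ of $\Z[x]$ with $\chi(x)=\sqrt d$ is positive on every nonzero object, and $\chi(z)=n$.

The generators of the Cuntz algebra $\cO_n$ have degree $1$. They are written $t_1,\dots,t_n$, or $s_1,\dots,s_n$ in a second copy. For a word $I=(i_1,\dots,i_k)$ we put $t_I=t_{i_1}\cdots t_{i_k}$.

\subsection{The algebras $\cO_w$}\label{Ow}
Let $w=x^j$ with $j\geq0$. Identify each morphism $T\in\Hom(z^kw,z^lw)$ with $1_z\otimes T$, and give it degree $l-k$. As in [DR], composition makes
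$$\bigoplus_{s\in\Z}\ \varinjlim_k\ \Hom(z^kw,z^{k+s}w)$$
a graded $*$-algebra. Its part of degree $0$ has a unique C*-completion, which is an AF algebra $C_w$.

The graded algebra has exactly one C*-norm for which the circle action defined by the grading is isometric. Indeed, left multiplication on the Hilbert $C_w$-module given by the projection onto degree $0$ provides one. For any other, averaging over the circle is a faithful expectation, so this representation is isometric. We denote the completion by $\cO_w$.

It follows that a degree-preserving $*$-homomorphism $\varphi$ from the graded algebra into a C*-algebra with a circle action extends to $\cO_w$: consider the norm $\max(\|a\|,\|\varphi(a)\|)$. The extension is isometric if $\varphi$ is injective.

In particular $T\mapsto T\otimes1_x$ defines an inclusion $\cO_w\subset\cO_{wx}$. By the first formula of \eqref{pt}, $\tr_x$ is contractive, so it extends to a conditional expectation $E:\cO_{wx}\to\cO_w$.

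\subsection{The algebras $D_w$ and $S_n$}\label{aper}
We take fixed points under the diagonal circle action:
$$D_w=(\cO_w\otimes\cO_n)^{\mathbb T},\qquad S_n=(\cO_n\otimes\cO_n)^{\mathbb T}.$$
Let $D$ be one of these algebras. It is the closed span of the \textbf{monomials} $a\otimes t_It_J^*$, where $a$ is an algebraic element of degree $|J|-|I|$. We call this degree the \textbf{level} of the monomial, and write $D^{(s)}$ for the closed span of the monomials of level $s$. The circle action on the first factor gives a faithful expectation $\Pi$ onto $D^{(0)}$. This last algebra is $C_w\otimes U_n$ or $U_n\otimes U_n$. We identify $U_n$ with $1\otimes U_n\subset D$.

\begin{lem}
\begin{enumerate}
\item If $y$ is a finite sum of monomials, there is a nonzero projection $p$, in one of the standard matrix subalgebras of $U_n$, such that $pyp=\Pi(y)p$ and $\|\Pi(y)p\|=\|\Pi(y)\|$.
\item Every nonzero ideal of $D$ has nonzero intersection with $D^{(0)}$.
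\item Every tracial state $\tau$ of $D$ satisfies $\tau=\tau\Pi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is the argument of J. Cuntz [Cu]. Suppose that the words occurring in $y$ have length at most $k$. Let $L$ be the word $(1,\dots,1,2)$ of length $k+1$, and put
$$p=\sum_{|K|=k}t_Kt_Lt_L^*t_K^*.$$
Two distinct occurrences of $L$ in a word cannot overlap. Hence $pt_It_J^*p=0$ when $|I|,|J|\leq k$ and $|I|\neq|J|$. Moreover $p$ lies in the relative commutant in $U_n$ of the matrix algebra spanned by the $t_It_J^*$ with $|I|=|J|=k$. Both assertions follow.

(2) Let $\mathcal I$ be an ideal with $\mathcal I\cap D^{(0)}=0$. The quotient map is isometric on $D^{(0)}$, so (1) gives $\|\Pi(y)\|\leq\|y+\mathcal I\|$, first for sums of monomials and then for all $y$. Thus $\Pi(\mathcal I)=0$, and $\mathcal I=0$.

(3) Let $y=a\otimes t_It_J^*$ with $|I|\neq|J|$, and let $k\geq|I|,|J|$. The projections $p_K=t_Kt_K^*$, $|K|=k$, have sum $1$ and trace $n^{-k}$. If $p_Kyp_K\neq0$, there is an infinite word $\omega$ such that $I\omega$ and $J\omega$ both begin with $K$. This determines $K$ by periodicity. Hence
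$$|\tau(y)|=\Big|\sum_K\tau(p_Kyp_K)\Big|\leq n^{-k}\|y\|,$$
and we let $k$ tend to infinity.
\end{proof}

\subsection{Structure of $D_{\un}$ and $D_x$}\label{struct}

\begin{prop}
For $w=\un$ and for $w=x$, the algebra $U_n\otimes D_w$ is isomorphic to $U_n$.
\end{prop}

\begin{proof}
We write $D=D_w$ and check the hypotheses of the theorem in \ref{class}.

\emph{Simplicity.} By \ref{aper}, a nonzero ideal meets $C_w\otimes U_n$. It therefore contains $p\otimes1$ for a nonzero projection $p$ in some $\End(z^kw)$. By the fusion rules, $w$ is a subobject of the range of $1_{z^l}\otimes p$ for some $l$. Choose an isometry $V\in\Hom(w,z^{k+l}w)$ with $pV=V$ in $\cO_w$. The ideal contains
$$\sum_{|K|=k+l}(V\otimes t_K^*)^*(p\otimes1)(V\otimes t_K^*)=1 .$$

\emph{Nuclearity and $K$-theory.} Let $r'=\iota r\otimes1_w\in\Hom(w,zw)$. The column $v=(r'\otimes t_i^*)_{1\leq i\leq n}$ has entries of level $1$, and $v^*v=1$. So $D^{(0)}$ and $D^{(-1)}$ generate $D$, and $D^{(0)}$ acts faithfully and by compact operators on the correspondence $D^{(-1)}$. By gauge-invariant uniqueness [Ka, 6.4], $D$ is the Cuntz--Pimsner algebra of this correspondence. As $D^{(0)}$ is AF, the algebra $D$ is nuclear and satisfies the UCT, and there is an exact sequence [Ka, 7.4, 8.6, 8.8]
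$$0\to K_1(D)\to K_0(D^{(0)})\xrightarrow{\,1-\alpha\,}K_0(D^{(0)})\to K_0(D)\to0 .$$
Here $\alpha[p]$ is the class of the module $pD^{(-1)}$. Left multiplication by $v$ shows that it equals $[vpv^*]$.

The group $K_0(\End(z^kw))$ is freely generated by the simple subobjects of $z^kw$. In $\Z[x]$, it consists of the products of $w$ with a polynomial in $z$ of degree at most $k$. Dividing by $z^kw$ and putting $\zeta=z^{-1}$, we get
$$K_0(C_w)=\Z[\zeta],\qquad K_0(D^{(0)})=\Z[1/n][\zeta],\qquad[1]=1 .$$
For a projection $p\in\End(z^kw)$, the matrix $v(p\otimes1)v^*$ is the direct sum of $n$ copies of $r'pr'^*\otimes1$. The projection $r'pr'^*$ belongs to $\End(z^{k+1}w)$, and its range is isomorphic to that of $p$. So $\alpha$ is multiplication by $n\zeta$. It follows that $K_1(D)=0$ and $(K_0(D),[1])=(\Z[1/n],1)$.

\emph{Traces.} A tracial state of $D$ is determined by its restriction to the AF algebra $D^{(0)}$, hence by its values on $K_0(D^{(0)})$. These values factor through $K_0(D)=\Z[1/n]$. So there is at most one tracial state.

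To construct one, let $\tau_0$ be the trace of $C_w$ which gives a projection of $\End(z^kw)$ with range $u$ the value $\chi(u)/n^k\chi(w)$. For homogeneous elements of degree $s$ we have
$$\tau_0(a'^*a)=n^s\tau_0(aa'^*)\ \text{ in }\cO_w,\qquad \tr(c'^*c)=n^s\tr(cc'^*)\ \text{ in }\cO_n .$$
The two degrees in a monomial are opposite, so $(\tau_0\otimes\tr)\Pi$ is a trace.

Thus $U_n\otimes D$ satisfies the hypotheses of \ref{class} and has the invariant of $U_n$.
\end{proof}

\subsection{The model inclusions}\label{model}
We put $P_n=U_n\otimes D_{\un}$ and $Q_n=U_n\otimes D_x$. The expectation of \ref{Ow} induces an expectation $E:Q_n\to P_n$.

\begin{prop}
$P_n\subset Q_n$ is a $(\lambda,d)$-inclusion. The $j$-th algebra of its tower is $U_n\otimes D_{x^{j+1}}$, and $\TL_j=\End(x^{j+1})$.
\end{prop}

\begin{proof}
Let $\mu=\delta(1_x\otimes r^*)(\iota^*\otimes1_x)\in\Hom(zx,x)$. For $T\in\Hom(z^kx,z^lx)$, the relation satisfied by $r$ gives
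$$E(\mu^*T)=(1_{z^l}\otimes\iota)(T\otimes1_x)(1_{z^k}\otimes r),$$
and then $\mu E(\mu^*T)=T$. We also have $\mu\mu^*=\lambda$ and $E(\mu^*\mu)=\iota\iota^*$. The elements $m_i=\mu\otimes t_i$ of $D_x$, $1\leq i\leq n$, therefore form a quasi-basis, with
$$\sum_im_im_i^*=\lambda,\qquad E(m_i^*m_j)=\delta_{ij}\,\iota\iota^* .$$

If $n=d$, then $\iota\iota^*=1$, and $m=(m_1,\dots,m_d)$ is a basis.

If $n=d+1$, then $1-\iota\iota^*=\kappa\kappa^*$ for an isometry $\kappa:\un\to z$. The column $(\kappa\otimes t_i^*)_i$ shows that $n[\kappa\kappa^*]=[1]$ in $K_0(P_n)$. The right $P_n$-module $Q_n$ has class $n[\iota\iota^*]=d[1]$. Since $P_n$ is UHF, this module is unitarily isomorphic to $P_n^d$. We choose a basis $m'$.

Finally, the last formula of \eqref{pt} shows that $E$ is faithful on the level $0$ part of each $D_{wx}$. It commutes with $\Pi$, so it is faithful on $D_{wx}$. Suppose that $D_w\subset D_{wx}$ is a $\lambda$-inclusion with quasi-basis $(b_i)$, and let $e=1_w\otimes rr^*$. By \eqref{pt}, $e$ implements $E$, and $\sum_ib_ieb_i^*$ is a projection with expectation $1$. So this projection is $1$, and every $a\in D_{wxx}$ satisfies
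$$a=\lambda\sum_iE(ab_ie)\,e\,b_i^* .$$
Moreover $c\mapsto ce$ is injective on $D_w$. Hence $D_{wxx}$ is the basic construction [W, 2.2], and $E$ is the dual expectation. We conclude by induction.
\end{proof}

\subsection{Averaging in the tower}\label{aver}
The next lemma shows that the relative commutants of the model are the algebras $\TL_j$. It says this in a form that will survive an inductive limit.

\begin{lem}
Let $y$ belong to the $j$-th algebra of the tower of $P_d\subset Q_d$, and let $\varepsilon>0$. There are finitely many $c_i\in P_d$ and an element $T\in\TL_j$ such that
$$\sum_ic_i^*c_i=1,\qquad\Big\|\sum_ic_i^*yc_i-T\Big\|<\varepsilon .$$
\end{lem}

\begin{proof}
The maps $y\mapsto\sum c_i^*yc_i$, with $c_i\in P_d$ and $\sum c_i^*c_i=1$, are contractions, and they are stable under composition. Put $w=x^{j+1}$. We may assume that $y$ is a finite sum of tensors of a matrix unit of the factor $U_d$ with a monomial of $D_w$. We send $y$ into $\End(w)$ in three steps.

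First take for $c_i$ the matrix units $f_{1i}$ of a large enough matrix subalgebra of the factor $U_d$. The result is a finite sum $y'$ of monomials of $D_w$.

Next let $p$ be the projection associated with $y'$ in \ref{aper}. Take for $c_i$ matrix units $g_{1i}$ of a large enough matrix subalgebra of $U_d\subset D_w$, with $g_{11}\leq p$. The monomials of nonzero level disappear, and those of level $0$ are sent into $C_w\otimes1$. The result is $T'\otimes1$, with $T'\in\End(z^kw)$ for some $k$.

Finally let $V=r^{\otimes k}\in\Hom(\un,z^k)$, and take the elements $V\otimes t_K^*$, $|K|=k$. The result is $(V\otimes1_w)^*T'(V\otimes1_w)\in\End(w)$.
\end{proof}

\section{Morphisms associated with a basis}

\subsection{An embedding of $S_n$}\label{Sn}

\begin{lem}
There is a unital embedding of $U_n\otimes S_n$ in $U_n$.
\end{lem}

\begin{proof}
The element $\sum_is_i\otimes t_i^*$ is a unitary of level $1$. So $S_n$ is a crossed product of $U_n\otimes U_n$ by $\Z$. It is nuclear, satisfies the UCT and has a tracial state, and the Pimsner--Voiculescu sequence gives $K_0=K_1=\Z[1/n]$ with $[1]=1$. By \ref{aper} it is simple and its tracial state is unique.

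The Bunce--Deddens algebra $B_n=C(\mathbb R/\Z)\rtimes(\Z[1/n]/\Z)$ has the same properties, except that $K_1(B_n)=\Z$. By \ref{class}, $U_n\otimes S_n\simeq U_n\otimes B_n$. Expansion in base $n$ is an equivariant surjection from $\{0,\dots,n-1\}^{\mathbb N}$ onto $\mathbb R/\Z$. It embeds $B_n$ in
$$C(\{0,\dots,n-1\}^{\mathbb N})\rtimes(\Z[1/n]/\Z)\simeq U_n .\qedhere$$
\end{proof}

We fix such an embedding for $n=d$ and for $n=d+1$.

\subsection{The morphisms $\Phi_n^b$}\label{Phi}

\begin{prop}
To each $(\lambda,d)$-inclusion $N\subset M$ with a basis $b$ one can associate morphisms
$$\Phi_n^b:Q_n\to U_n\otimes M\qquad(n=d,\ d+1)$$
with the following properties.
\begin{enumerate}
\item If $f$ is a morphism defined on $M$, then $(\id\otimes f)\Phi_n^b=\Phi_n^{f(b)}$.
\item If $b(s)$ is a continuous path of bases, then $s\mapsto\Phi_n^{b(s)}(a)$ is continuous for every $a\in Q_n$.
\item The bases $\Phi_d^b(m)$ and $1\otimes b$ of $U_d\otimes M$ are joined by a continuous path of bases.
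\end{enumerate}
\end{prop}

\begin{proof}
We use the functor $F$ of \ref{F}. The correspondence $H=F(z)$ is $M$ if $n=d$, and $M\oplus N$ if $n=d+1$. As a right $N$-module it has an orthonormal basis $h_1,\dots,h_n$, formed by the $b_i$ and, in the second case, the unit of $N$. The vectors
$$h_I=h_{i_k}\otimes\dots\otimes h_{i_1},\qquad I=(i_1,\dots,i_k),$$
form an orthonormal basis of $F(z^k)$. The vectors $h_I\otimes1$ form one of the right $M$-module $F(z^kx)$. For $T\in\Hom(z^kx,z^lx)$ we put
$$\varphi(T)=\sum_{|I|=l,\ |J|=k}s_Is_J^*\otimes\big\langle h_I\otimes1,\,F(T)(h_J\otimes1)\big\rangle\ \in\ \cO_n\otimes M .$$

Since $F(1_z\otimes T)=1_H\otimes F(T)$ and $\sum_is_is_i^*=1$, we have $\varphi(1_z\otimes T)=\varphi(T)$. The coefficients above are the entries of the matrix of $F(T)$ in orthonormal bases. Hence $\varphi$ is a unital $*$-homomorphism. It preserves degrees, so it extends to $\cO_x$ by \ref{Ow}.

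The image of $r:\un\to xx$ under $F$ is the inclusion of $N$ in $M$, whose adjoint is $E$. Therefore
$$\big\langle h_I,\,F(\tr_x(T))h_J\big\rangle=E\big(\big\langle h_I\otimes1,\,F(T)(h_J\otimes1)\big\rangle\big),$$
and $\varphi E=(\id\otimes E)\varphi$.

After reordering the factors, $\varphi\otimes\id_{\cO_n}$ sends $D_x$ into $S_n\otimes M$. We tensor this map with $U_n$ and compose with the embedding of \ref{Sn}. This defines the morphism $\Phi_n^b$.

(1) By \ref{morph}, $f(b)$ is a basis. Applying $f$ to each tensor factor gives maps between the correspondences of the two inclusions. They are compatible with the inner products, with the two isometries of \ref{F} and with their adjoints. So $f$ carries the matrix of $F(T)$ for $b$ to the matrix of $F(T)$ for $f(b)$.

(2) A path of bases is a basis of $C([0,1])\otimes M$. Apply (1) to the evaluation maps.

(3) For $n=d$, the map $F(\mu):M\otimes_NM\to M$ is the multiplication. Hence $\varphi(\mu)=\sum_js_j^*\otimes b_j$, and the image of $m_i$ in $S_d\otimes M$ is
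$$\sum_j(s_j^*\otimes t_i)\otimes b_j .$$
So $\Phi_d^b(m)=(1\otimes b)u$ for a unitary $u$ of $\Mat_d(U_d\otimes1)$. The unitary group of this UHF algebra is connected.
\end{proof}

\section{Action of the Temperley--Lieb category on the Jiang--Su algebra}

\subsection{An inclusion of dimension drop algebras}\label{drop}
Consider the inclusion of UHF algebras
$$P=U_{d+1}\otimes P_d\ \subset\ Q=U_{d+1}\otimes Q_d .$$
Both models have a morphism into it:
$$\theta_0:Q_d\to Q,\quad a\mapsto1\otimes a,\qquad\qquad\theta_1=\Phi_{d+1}^m:Q_{d+1}\to Q .$$
They are injective because their domains are simple. We put
\begin{align*}
B&=\{f\in C([0,1],Q):\ f(0)\in\theta_0(Q_d),\ f(1)\in\theta_1(Q_{d+1})\},\\
A&=\{f\in C([0,1],P):\ f(0)\in\theta_0(P_d),\ f(1)\in\theta_1(P_{d+1})\}.
\end{align*}
For $f\in B$ we write $f(0)=\theta_0(f_0)$ and $f(1)=\theta_1(f_1)$. Applying $E$ pointwise gives a conditional expectation from $B$ onto $A$.

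\begin{prop}
$A\subset B$ is a $(\lambda,d)$-inclusion. Both algebras are separable and nuclear, satisfy the UCT, and have $(K_0,[1],K_1)=(\Z,1,0)$.
\end{prop}

\begin{proof}
The bases $\theta_0(m)$ and $\theta_1(m')$ of $Q$ differ by a unitary of the UHF algebra $\Mat_d(P)$. They are therefore joined by a path of bases. This path is a basis $\beta$ of $B$ over $A$.

Each of $A$ and $B$ is an extension of $U_d\oplus U_{d+1}$ by the suspension of $U_{d(d+1)}$. Up to sign, the exponential map of this extension is
$$\Z[1/d]\oplus\Z[1/(d+1)]\to\Z[1/d(d+1)],\qquad(a,a')\mapsto a'-a .$$
Since $d$ and $d+1$ are coprime, it is surjective and its kernel is $\Z(1,1)$.
\end{proof}

\subsection{The connecting morphism}\label{psi}

\begin{prop}
There is a morphism $\psi:B\to\JS\otimes B$ such that, for $C=A$ and for $C=B$:
\begin{enumerate}
\item for every proper ideal $\mathcal J$ of $C$, the induced map $C\to\JS\otimes(C/\mathcal J)$ is injective;
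\item all tracial states of $\JS\otimes C$ have the same restriction to $\psi(C)$.
\end{enumerate}
\end{prop}

\begin{proof}
We define a continuous path of morphisms
$$\Psi_s:B\to U_{d+1}\otimes U_d\otimes B\qquad(0\leq s\leq2).$$
For $0\leq s\leq1$ we put
$$\Psi_s(f)=(\id\otimes\Phi_d^\beta)(f(s)).$$
Then $\Psi_0(f)=1\otimes\Phi_d^\beta(f_0)$ belongs to $1\otimes U_d\otimes B$. By \ref{Phi}(1),
$$\Psi_1(f)=(\id\otimes\Phi_d^\beta)\Phi_{d+1}^m(f_1)=\Phi_{d+1}^{\gamma(1)}(f_1),\qquad\text{where }\gamma(1)=\Phi_d^\beta(m).$$
By \ref{Phi}(3) there is a path $\gamma(s)$, $1\leq s\leq2$, of bases of $U_d\otimes B$ with $\gamma(2)=1\otimes\beta$. For these values of $s$ we put
$$\Psi_s(f)=\Phi_{d+1}^{\gamma(s)}(f_1).$$
This is continuous by \ref{Phi}(2). Applying \ref{Phi}(1) to the morphism $a\mapsto1\otimes a$ from $B$ to $U_d\otimes B$, we see that $\Psi_2(f)$ belongs to $U_{d+1}\otimes1\otimes B$.

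The path $\Psi$ is thus a morphism from $B$ to $Y\otimes B$, where $Y$ is the algebra of paths in $U_{d+1}\otimes U_d$ from $1\otimes U_d$ to $U_{d+1}\otimes1$. We obtain $\psi$ by composing with a unital embedding of $Y$ in $\JS$ (\ref{class}).

For every $s$, the element $\Psi_s(f)$ is the image of $f(\min(s,1))$ under a unital $*$-homomorphism defined on a UHF algebra. This remark gives both properties.

(1) The map $Y\otimes(C/\mathcal J)\to\JS\otimes(C/\mathcal J)$ is injective. So if $f\in C$ is in the kernel, each $\Psi_s(f)$ vanishes in the nonzero algebra $U_{d+1}\otimes U_d\otimes(C/\mathcal J)$. Since $P$ and $Q$ are simple, $f(s)=0$ for all $s\in[0,1]$.

(2) A tracial state of $\JS\otimes C$ has the form $\tau_\JS\otimes\sigma$, with $\sigma$ a tracial state of $C$. The restriction of $\tau_\JS$ to $Y$ is $g\mapsto\int\tr(g(s))\,d\nu(s)$ for a probability measure $\nu$ on $[0,2]$. Hence
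$$(\tau_\JS\otimes\sigma)(\psi(f))=\int(\tr\otimes\sigma)(\Psi_s(f))\,d\nu(s)=\int\tr\big(f(\min(s,1))\big)\,d\nu(s),$$
which does not depend on $\sigma$.
\end{proof}

\subsection{The inclusion $N\subset M$}\label{lim}
Put $A_k=\JS^{\otimes k}\otimes A$ and $B_k=\JS^{\otimes k}\otimes B$. The injective morphisms $\id\otimes\psi$ give a ladder of commuting squares:
$$\begin{matrix}
B_0&\subset&B_1&\subset&B_2&\subset&\cdots&\subset&M\\
\cup&&\cup&&\cup&&&&\cup\\
A_0&\subset&A_1&\subset&A_2&\subset&\cdots&\subset&N
\end{matrix}$$
Its limit in norm is a $(\lambda,d)$-inclusion $N\subset M$, with basis $\beta$.

\begin{prop}
The algebras $N$ and $M$ are isomorphic to $\JS$.
\end{prop}

\begin{proof}
Let $C$ be $A$ or $B$, and put $C_k=\JS^{\otimes k}\otimes C$.

Let $\mathcal I$ be a proper ideal of the limit. Since $\JS$ is simple and nuclear, $\mathcal I\cap C_{k+1}=\JS^{\otimes(k+1)}\otimes\mathcal J$ for a proper ideal $\mathcal J$ of $C$. By \ref{psi}(1), $\mathcal I\cap C_k=0$. This holds for every $k$, so the limit is simple.

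Each $C_k$ has a tracial state, so the limit has one by compactness. By \ref{psi}(2), all tracial states of $C_{k+1}$ agree on $C_k$. So the limit has only one.

By \ref{drop}, each $C_k$ has $(K_0,[1],K_1)=(\Z,1,0)$. The connecting maps are unital, so the limit has the same invariant. It is separable, nuclear and $\JS$-stable, and it satisfies the UCT. We conclude by \ref{class}.
\end{proof}

\subsection{Relative commutants}\label{comm}

\begin{prop}
For every $j\geq0$ we have $N'\cap M_j=\TL_j$.
\end{prop}

\begin{proof}
The centre of $N$ is trivial, so $\E$ restricts to a faithful state on $N'\cap M_j$. It suffices to show that an element $y\in N'\cap M_j$ with $\|y\|\leq1$ and
$$\E(T^*y)=0\qquad(T\in\TL_j)$$
is zero.

Let $0<\varepsilon<1$. For large $k$, the $j$-th algebra of the tower of $A_k\subset B_k$ contains a contraction $y_k$ with $\|y-y_k\|<\varepsilon$. The map $f\mapsto f_0$ gives a surjective morphism
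$$\pi:B_k\to\JS^{\otimes k}\otimes Q_d .$$
Since $\JS^{\otimes k}\otimes U_d\simeq U_d$, its target is isomorphic, as an inclusion, to the model $P_d\subset Q_d$. We extend $\pi$ to the towers. It is isometric on $\TL_j$, where it preserves the Markov trace, and we identify $\TL_j$ with its image. Put $y'=\pi(y_k)$.

By \ref{aver} there are a column $c$ over $\pi(A_k)$ with $c^*c=1$, and an element $T\in\TL_j$, such that
$$\|c^*(1\otimes y')c-T\|<\varepsilon .$$
Lift $c$ to a column $\tilde c$ of norm $1$ over $A_k$. Since $y$ commutes with $A_k$, we have $\|(1\otimes y_k)\tilde c-\tilde cy_k\|\leq2\varepsilon$. Applying $\pi$ and multiplying by $c^*$ gives $\|c^*(1\otimes y')c-y'\|\leq2\varepsilon$. So
$$\|y'-T\|<3\varepsilon,\qquad\|T\|\leq4 .$$
It follows that
$$\|\E(y'^*y')\|\leq3\varepsilon+\|\E(T^*y')\|\leq3\varepsilon+\|\E(T^*(y_k-y))\|\leq7\varepsilon .$$
On the other hand $\E(y_k^*y_k)$ is within $2\varepsilon$ of the scalar $\E(y^*y)$, and so is its image $\E(y'^*y')$. Hence $\E(y^*y)\leq9\varepsilon$. As $\varepsilon$ is arbitrary, $y=0$.
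\end{proof}

\subsection{Conclusion}\label{concl}
The propositions of \ref{lim} and \ref{comm} prove the first assertion of the theorem of the introduction. The result passes to every simple $\JS$-stable algebra.

\begin{cor}
Let $C$ be a simple unital C*-algebra with $C\simeq C\otimes\JS$. For every $\lambda\geq4$, it has an irreducible subalgebra of index $\lambda$, isomorphic to $C$, whose relative commutants in the tower are the Temperley--Lieb algebras. For every $q\in(0,1]$, the representation category of $SO_q(3)$ acts outerly on $C$.
\end{cor}

\begin{proof}
Consider $C\otimes N\subset C\otimes M$. Let $y\in C\otimes M_j$ commute with $C\otimes N$. Its slices $(\id\otimes\omega)(y)$ are central in $C$, hence scalar. So $y\in1\otimes M_j$, and then $y\in1\otimes\TL_j$ by \ref{comm}. The last assertion follows from \ref{F}.
\end{proof}

\section{Values of the index}

\subsection{The rank of an inclusion}\label{rank}
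Let $M$ be a simple C*-algebra with a unique tracial state $\tau$. The rank of a finitely generated projective right $M$-module is the value of $\tau$ on its class. It is positive if the module is nonzero. For correspondences which are finitely generated and projective on the right, uniqueness of $\tau$ makes the rank multiplicative under tensor products.

If $N\subset M$ is a $\lambda$-inclusion, we call the rank of $M\otimes_NM$ the \textbf{rank of the inclusion}. A $(\lambda,d)$-inclusion has rank $d$. The following lemma is the usual Perron--Frobenius argument (compare [J], [W]).

\begin{lem}
Let $N\subset M$ be a $\lambda$-inclusion of rank $\rho$. If $\lambda<4$, then $\rho=\lambda=4\cos^2(\pi/l)$ for an integer $l\geq3$. If $\lambda\geq4$, then $\rho\geq4$.
\end{lem}

\begin{proof}
We proceed as in \ref{F}, with the opposite shading. The even Temperley--Lieb diagrams act on the tensor powers of $M\otimes_NM$. The expectations are faithful, so a morphism acts as zero exactly when it is null for the Markov trace.

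If $\lambda<4$, Jones's restriction gives $\lambda=4\cos^2(\pi/l)$ ([J], [W]). The objects $x_{2j}$ with $2j\leq l-2$ then give nonzero correspondences, which obey the fusion rules of the graph $A_{l-1}$. Their ranks form a positive eigenvector, with eigenvalue $\rho$, of the matrix of multiplication by $x^2$. The Perron--Frobenius eigenvalue of this matrix is $4\cos^2(\pi/l)$. So $\rho=\lambda$.

If $\lambda\geq4$, the same holds with the graph $A_\infty$. The existence of a positive eigenvector shows that $\rho$ bounds the norm of every finite truncation of the matrix. These norms tend to $4$.
\end{proof}

\subsection{The set of indices}

\begin{thm}
Let $M$ be $\JS$ or an infinite-dimensional UHF algebra. The set of indices of the irreducible subalgebras of finite index in $M$ is $\{1,2,3\}\cup[4,\infty)$.

For $M=\JS$, the set of pairs $(\text{index},\text{rank})$ of these subalgebras is
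$$\{(1,1),(2,2),(3,3)\}\ \cup\ \big([4,\infty)\times\{4,5,6,\dots\}\big).$$
\end{thm}

\begin{proof}
The rank of an inclusion is rational, and it is an integer when $M=\JS$. By \ref{rank}, an index less than $4$ is both rational and an algebraic integer. So it is $1$, $2$ or $3$, and it equals the rank. The same lemma gives the restriction on the rank when the index is at least $4$.

All the values and pairs with $\lambda\geq4$ are realized in \ref{concl}. For $p=2$ or $3$, let $\Z/p\Z$ permute cyclically the factors of $\JS^{\otimes p}\simeq\JS$. This action is outer on the weak closure $R^{\otimes p}$. Its fixed point algebra is therefore irreducible, and it has index $p$ ([W], [I2]). We pass to UHF algebras by tensoring, as in \ref{concl}.
\end{proof}

\subsection{Remark on the weak closure}\label{weak}
Let $N\subset M$ be the inclusion of \ref{lim}, and let $\tau$ be the trace of $M$. The trace $\mathrm{Tr}\otimes\tau$ of $M_1\simeq\Mat_d(N)$ restricts to $d\tau$ on $M$, and it takes the value $\tau(E(a))$ at $ae_1$. Together with the inequality $E(a)\geq\lambda^{-1}a$ for $a\geq0$, this gives
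$$\lambda^{-1}\tau\leq\tau E\leq d\tau .$$
So $E$ extends normally to the weak closures in the representation of $\tau$. These form an inclusion of hyperfinite $\mathrm{II}_1$ factors of Jones index $d$, and the extension of $E$ still has index $\lambda$. If $\lambda\neq d$, this inclusion has two different normal conditional expectations, so it is reducible. The non-integer indices obtained here therefore belong to the C*-algebraic inclusions only, and give no new value for $R$.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[BC] D. Bisch and J. C\'aceres : New hyperfinite subfactors with infinite depth. {\it Preprint (2025).}

[CETWW] J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter : Nuclear dimension of simple C*-algebras. {\it Invent. Math. 224 (2021), 245--290.}

[Cu] J. Cuntz : Simple C*-algebras generated by isometries. {\it Comm. Math. Phys. 57 (1977), 173--185.}

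[Da] M.-C. David : C*-groupo\"{\i}des quantiques et inclusions de facteurs : structure sym\'etrique et autodualit\'e, action sur le facteur hyperfini de type $\mathrm{II}_1$. {\it J. Operator Theory 54 (2005), 27--68.}

[DR] S. Doplicher and J. E. Roberts : A new duality theory for compact groups. {\it Invent. Math. 98 (1989), 157--218.}

[EG] S. Evington and S. Gir\'on Pacheco : Anomalous symmetries of classifiable C*-algebras. {\it Studia Math. 270 (2023), 73--101.}

[GHJ] F. M. Goodman, P. de la Harpe and V. F. R. Jones : Coxeter graphs and towers of algebras. {\it MSRI Publications 14 (1989).}

[GKN] S. Gir\'on Pacheco, K. Kitamura and R. Neagu : Quasicentral approximation properties for actions of unitary tensor categories. {\it arXiv:2612.07496.}

[I1] M. Izumi : Subalgebras of infinite C*-algebras with finite Watatani indices I. Cuntz algebras. {\it Comm. Math. Phys. 155 (1993), 157--182.}

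[I2] M. Izumi : Inclusions of simple C*-algebras. {\it J. Reine Angew. Math. 547 (2002), 97--138.}

[J] V. F. R. Jones : Index for subfactors. {\it Invent. Math. 72 (1983), 1--25.}

[JS] X. Jiang and H. Su : On a simple unital projectionless C*-algebra. {\it Amer. J. Math. 121 (1999), 359--413.}

[K1] K. Kitamura : Actions of tensor categories on Kirchberg algebras. {\it Preprint (2024).}

[K2] K. Kitamura : Classifiable C*-algebras have quantum symmetries. {\it arXiv:2609.16999.}

[Ka] T. Katsura : On C*-algebras associated with C*-correspondences. {\it J. Funct. Anal. 217 (2004), 366--401.}

[NT] S. Neshveyev and L. Tuset : Compact quantum groups and their representation categories. {\it Cours Sp\'ecialis\'es 20, Soc. Math. France (2013).}

[NV] D. Nikshych and L. Vainerman : A characterization of depth 2 subfactors of $\mathrm{II}_1$ factors. {\it J. Funct. Anal. 171 (2000), 278--307.}

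[Po1] S. Popa : Markov traces on universal Jones algebras and subfactors of finite index. {\it Invent. Math. 111 (1993), 375--405.}

[Po2] S. Popa : W*-representations of subfactors and restrictions on the Jones index. {\it Enseign. Math. 69 (2023), 149--215.}

[RW] M. R{\o}rdam and W. Winter : The Jiang--Su algebra revisited. {\it J. Reine Angew. Math. 642 (2010), 129--155.}

[Su] Y. Suzuki : Every countable group admits amenable actions on stably finite simple C*-algebras. {\it Preprint (2022).}

[TW] A. S. Toms and W. Winter : Strongly self-absorbing C*-algebras. {\it Trans. Amer. Math. Soc. 359 (2007), 3999--4029.}

[TWW] A. Tikuisis, S. White and W. Winter : Quasidiagonality of nuclear C*-algebras. {\it Ann. of Math. 185 (2017), 229--284.}

[W] Y. Watatani : Index for C*-subalgebras. {\it Mem. Amer. Math. Soc. 424 (1990).}

\endgroup
\end{document}
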